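\documentclass[12pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\dist}{\mathrm{d}}
\newcommand{\m}[1]{\mathcal{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{Infinite generalized polygons with three points on each line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $d \geq 10^5$ and every infinite cardinal $t$ there is a generalized $2d$-gon of order $(2,t)$. Thus the question of Tits on the existence of semi-finite generalized polygons has a positive answer even for the smallest possible line size. We also show that every finite generalized hexagon of order $(q,1)$ with $q \geq 7$ is a full subgeometry of a semi-finite generalized hexagon. For these $q$ this answers a question of Bishnoi and De Bruyn.
\end{abstract}

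\medskip \noindent {\small \textbf{MSC2020:} 51E12, 05B25}

\section{Introduction}

A generalized $k$-gon is a point-line geometry with an incidence graph of diameter $k$ and girth $2k$. These geometries go back to Tits \cite{Tits}. One has order $(s,t)$ if all its lines have $s+1$ points and all its points are on $t+1$ lines, and it is thick if $s,t \geq 2$. Finite thick examples are scarce: Feit and Higman \cite{FH} showed that they have $k \in \{2,3,4,6,8\}$. When $s$ and $t$ are both infinite, the free construction of Tits \cite{Tits2} gives examples for every $k$.

Tits asked about the mixed case \cite[Appendix E, Problem 5]{VM}: can a thick generalized polygon be \emph{semi-finite}, that is, have $s$ finite and $t$ infinite? Since $s=t$ for thick polygons with $k$ odd, the question concerns $2d$-gons. The results in the literature are all negative, and they start with $s=2$. Cameron \cite{Ca} proved that a generalized quadrangle with three points on each line is finite. This was extended to $s=3$ by Brouwer \cite{Br} and Kantor, and to $s=4$ by Cherlin \cite{Ch}. Bishnoi and De Bruyn proved that a generalized hexagon of order $(2,t)$ is finite if it has a subhexagon of order $(2,2)$ \cite{BD1}. They then obtained the same conclusion for hexagons with a full subgeometry isomorphic to the split Cayley hexagon $\mathrm{H}(q)$ or its dual, for $q \leq 4$ \cite{BD2}.

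We show that three points on each line do not force a generalized polygon to be finite.

\begin{thm} \label{thm:main1}
For every integer $d \geq 10^5$ and every infinite cardinal $t$ there exists a generalized $2d$-gon of order $(2,t)$.
\end{thm}

\noindent The flags of a projective plane of order $q$ are the points of a generalized hexagon of order $(q,1)$, and all hexagons of this order arise in this way. For the plane $\mathrm{PG}(2,q)$ the hexagon is denoted by $\mathrm{H}(q,1)$. Question (2) of \cite{BD2} asks whether a semi-finite hexagon can contain $\mathrm{H}(q,1)$.

\begin{thm} \label{thm:main2}
Let $\m H$ be a finite generalized hexagon of order $(q,1)$ with $q \geq 7$, and let $t$ be an infinite cardinal. Then $\m H$ is a full subgeometry of a generalized hexagon of order $(q,t)$.
\end{thm}

Both proofs build on two known ideas. As in the free construction \cite{Tits2}, we repeatedly join distant points by new paths. With finite lines this process can get stuck, because a point may come to lie at distance exactly $d$ from all points of a line. We prevent this by deciding all future distances in advance. The resulting functions are modelled on De Bruyn's valuations \cite{DB}, which were used in \cite{BD1,BD2} to prove non-existence.

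The work lies in extending these decisions to a new path. Long lines have spare points that absorb all conflicts, and the proof of Theorem \ref{thm:main2} is accordingly short. With three points on a line there are no spare points: the distances to two points determine the distance to the third, and one choice can force others arbitrarily far away. We treat the extension as the problem of completing a two-dimensional array with a prescribed boundary. Section \ref{sec:col} solves this problem along a path, and Section \ref{sec:proof1} assembles the solutions. The bound $10^5$ has not been optimized, but the method does not reach small $d$. No computer is used.

\section{Basic definitions and properties} \label{sec:def}

Throughout, $d \geq 3$ is an integer and
\[ n := d-1. \]
A \emph{geometry} is a partial linear space in which every point is on a line. We identify lines with sets of points. A subgeometry is \emph{full} if its lines have no further points in the larger geometry. Distance in the point graph is denoted by $\dist$.

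A \emph{path} of length $m$ consists of distinct points $w_0, \dots, w_m$, its \emph{vertices}, and distinct lines $L_j \ni w_{j-1}, w_j$ for $1 \leq j \leq m$, where $L_j \cap L_k = \emptyset$ if $|j-k|>1$. The points of $L_1 \cup \dots \cup L_m$ other than $w_0$ and $w_m$ are its \emph{inner points}.

We call a geometry \emph{sparse} if its incidence graph has no cycle of length less than $4d$. In a sparse geometry every path of length at most $d$ is a geodesic, and two points at distance at most $n$ are joined by only one geodesic. Also, a line at distance at most $n$ from a point $u$ has only one point nearest to $u$.

We use one standard fact \cite[\S 1.5]{VM}: if all lines of a generalized $2d$-gon have at least three points, then all its points are on the same number of lines, and this number is at least two.

\section{Virtual distances} \label{sec:virt}

Let $\Gamma$ be a finite sparse geometry with $s+1 \geq 3$ points on each line. A \emph{virtual distance} on $\Gamma$ is a symmetric function $D$ on pairs of points with the following properties.
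\begin{enumerate}[(D1)]
\item If $\dist(u,v) \leq d$, then $D(u,v) = \dist(u,v)$.  Otherwise $D(u,v) \in \{n,d\}$.
\item For each point $u$ and each line $L$ there is a point $\pi_L(u) \in L$ such that $D(u,v) = D(u,\pi_L(u))+1$ for all other $v \in L$.
\end{enumerate}
We put $D(u,L) := D(u,\pi_L(u))$. Note that $D \leq \dist$, with equality wherever $D<n$. Note also that (D2) follows from (D1) when $\dist(u,L) \leq n$.

\begin{lem} \label{lem:unimodal}
Let $D$ be a virtual distance and let $u$ be a point.
\begin{enumerate}[$(1)$]
\item If $0 < D(u,w) < n$, then the last line of the geodesic from $u$ to $w$ is the only line $L \ni w$ with $\pi_L(u) \neq w$.
\item If $D(u,\cdot)<n$ on the vertices of a path, then its successive differences along the path consist of some terms $-1$, then at most one $0$, and then some terms $+1$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the uniqueness of geodesics. For (2), if the difference along $L_j$ is $0$ or $1$, then $\pi_{L_j}(u) \neq w_j$. By (1) we get $\pi_{L_{j+1}}(u) = w_j$, so the next difference is $1$.
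\end{proof}

A pair $\{x,y\}$ is \emph{open} if $D(x,y) = n < \dist(x,y)$. Then $\dist(x,y) \geq d+1$ by (D1). Hence $D(x,\cdot) \geq n$ on each line through $y$, and (D2) gives
\begin{equation} \label{eq:nbr}
D(x,v) = d \quad \text{for every neighbour $v$ of $y$.}
\end{equation}
To \emph{close} the pair is to add to $\Gamma$ a path $x = x_0, x_1, \dots, x_n = y$ whose lines have $s+1$ points and whose inner points are all new. Such a path is called an \emph{arc}.

\begin{lem} \label{lem:close}
The geometry $\Gamma'$ obtained by closing an open pair is sparse, and {\rm (D1)} still holds in $\Gamma'$ for all pairs of points of $\Gamma$.
\end{lem}
\begin{proof}
A new cycle contains the whole arc, so it has at least $n+d+1 = 2d$ lines. A new path of length at most $d$ between old points consists of the arc and at most one other line. Now use $D(x,y)=n$ and \eqref{eq:nbr}.
\end{proof}

\begin{lem} \label{lem:limit}
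Suppose that $(\Gamma_0,D_0)$ has an open pair, and that starting from it we can close open pairs in any order, extending the virtual distance each time. Then for every infinite cardinal $t$ there is a generalized $2d$-gon of order $(s,t)$ having $\Gamma_0$ as a full subgeometry.
\end{lem}
\begin{proof}
Close the open pairs in the order in which they appear, and let $(\m S, D)$ be the union of all stages. Then $\m S$ is sparse and has no open pairs. By (D2), every point has distance at most $n$ from every line, so the incidence graph has diameter at most $2d$. It also contains a cycle, since $\m S$ is connected and not a single line, and its points at distance $d$ from one end of an arc are joined to that end through each of their lines. Hence $\m S$ is a generalized $2d$-gon.

Every stage after the first has a point that is on only one line, so $\m S$ is not a finite stage. Thus $\m S$ is countably infinite, and so it has order $(s,\aleph_0)$. By the L\"owenheim--Skolem theorem, $\m S$ has an elementary extension of cardinality $t$, and this is a generalized $2d$-gon of order $(s,t)$.
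\end{proof}

\section{Columns and bridges} \label{sec:col}

In this section $s=2$ and $d \geq 10^5$. We fix $(\Gamma,D)$ and an open pair $\{x,y\}$. We close it by the arc $x_0,\dots,x_n$, and we denote the third point of the line $x_{i-1}x_i$ by $z_i$. Unless stated otherwise, points, lines and paths belong to $\Gamma$.

For integers $a,b$ with $|a-b| \leq 1$, put $a*b := a-1$ if $a=b$, and $a*b := \max\{a,b\}$ otherwise. Axiom (D2) says that the values of $D(u,\cdot)$ on a line have the form $a,b,a*b$. We apply $*$ to sequences term by term. A \emph{run} of a sequence is a maximal block of consecutive terms equal to $d$. A sequence is \emph{$r$-good} if all its runs have fewer than $r$ terms.

For a point $w$ and a line $L$ put
\begin{align*}
\delta_w(i) &:= \min\{D(x,w)+i,\ D(y,w)+n-i\} \qquad (0 \leq i \leq n), \\
\omega(w) &:= D(x,w)+D(y,w)-n, \\
I_L &:= [\alpha_L,\beta_L] := [\,n-D(x,L),\ D(y,L)\,], \qquad \omega(L) := \beta_L - \alpha_L .
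\end{align*}
We call $\omega$ the \emph{width}. If $w \neq x,y$, then $\omega(w) \geq 2$. Indeed, this follows from $\dist(x,y) \geq d+1$ when $D(x,w), D(y,w) < n$, and from \eqref{eq:nbr} otherwise. For $w \in L$ it follows that
\begin{equation} \label{eq:forced}
\begin{aligned}
\delta_w(i) &= D(x,w)+i \leq d && \text{if } i \leq \alpha_L, \\
\delta_w(i) &= D(y,w)+n-i \leq d && \text{if } i \geq \beta_L .
\end{aligned}
\end{equation}
Moreover $\delta_w \geq n$ on $I_L$, and $\delta_w \leq n$ outside $I_L$.

A \emph{column} at $w$ is a sequence $c(0),\dots,c(n)$ without two consecutive terms $n$, such that $c(i) = \delta_w(i)$ if $\delta_w(i) \leq d$, and $c(i) \in \{n,d\}$ otherwise. The columns at $x$ and $y$ are $0,1,\dots,n$ and its reverse. Since $\omega(w) \geq 2$ for all other $w$, consecutive terms of a column either differ by $1$ or are both $d$. Every point has a $10$-good column: put $n$ at every second position where $\delta_w > d$.

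Columns at the three points of $L$ are said to \emph{fill} $L$ if, for every $i \in I_L$, exactly one of them has the value $n$ at $i$.

\begin{lem} \label{lem:extend}
Suppose that a column $c_w$ is given at every point $w$, and that these columns fill all lines. Then $D$ extends to a virtual distance on $\Gamma'$ with
\[ D(x_i,w) = c_w(i), \qquad D(z_i,w) = c_w(i-1)*c_w(i). \]
\end{lem}
\begin{proof}
Two points of the arc have distance at most $n$, and for them we put $D = \dist$. For $0<i<n$, the distance from $x_i$ to $w$ in $\Gamma'$ is at least $\delta_w(i)$, with equality if $\delta_w(i) \leq n$. This gives (D1) for $x_i$. It then follows for $z_i$, whose distance to $w$ is one more than the smaller of those of $x_{i-1}$ and $x_i$. The old pairs are covered by Lemma \ref{lem:close}.

For an old point and a new line, (D2) holds by the definition of $*$. Let $L$ be an old line. For $x_i$ and $L$, it holds by assumption if $i \in I_L$, and by \eqref{eq:forced} otherwise. If $i-1,i \in I_L$, then the three pairs $(c_w(i-1),c_w(i))$ with $w \in L$ are $(n,d)$, $(d,n)$ and $(d,d)$, so $D(z_i,\cdot)$ takes the values $d,d,n$ on $L$. For all other $i$, it agrees on $L$ with $D(x_i,\cdot)$ or $D(x_{i-1},\cdot)$, by \eqref{eq:forced}.
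\end{proof}

Let $u$ and $v$ be sequences on an interval $I$. We call $v$ a \emph{successor} of $u$ if $v_j = u_j+1$ whenever $u_j<d$, while on each run of $u$ the terms of $v$ alternate between $n$ and $d$. So there are two choices on each run; passing from one to the other is a Kempe exchange.

\begin{lem} \label{lem:step}
Let $L = \{w,w',w''\}$ and let $c$ be a column at $w$. Let $c'$ be a successor of $c$ on $I_L$, with $c'(i) = \delta_{w'}(i)$ for $i \leq \alpha_L$ and for $i \geq \beta_L$. Then $c'$ and $c*c'$ are columns at $w'$ and $w''$, and the three columns fill $L$. Such a $c'$ exists if $w \in \{\pi_L(x),\pi_L(y)\}$, and also if $c$ is $300$-good and $\omega(L) \geq 300$.
\end{lem}
\begin{proof}
At each $i \in I_L$ exactly one of $c$, $c'$, $c*c'$ equals $n$, and none of them does so twice in a row. By \eqref{eq:forced}, they have the required values for $i \leq \alpha_L$ and $i \geq \beta_L$. The only other required values are terms $d$ next to a term $n$ at an end of $I_L$, and these are then correct too.

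Under either of the last two conditions, $c$ is not constantly $d$ on $I_L$. So no run contains both ends of $I_L$, and the two prescribed end values can be met independently.
\end{proof}

We now fix a rule for the remaining choices. Suppose that the values of $v$ at the ends of $I$ are prescribed, and let $k$ be an integer. A run of $u$ that contains no end of $I$ is called \emph{free}. It lies strictly between two positions $a<b$ of $I$ that are adjacent to it. The \emph{standard step} with index $k$ treats every free run as follows:
\begin{itemize}
\item if $k \equiv 0,\dots,5 \pmod{12}$, then $v_{a+1} = n$ if and only if $\lfloor a/3 \rfloor + \lfloor k/3 \rfloor$ is even;
\item if $k \equiv 6,\dots,11 \pmod{12}$, then $v_{b-1} = n$ if and only if $\lfloor b/3 \rfloor + \lfloor k/3 \rfloor$ is even.
\end{itemize}
A \emph{sweep} is a rectangular array $(u^k_j)$ together with intervals $I_k$, such that:
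\begin{enumerate}[(S1)]
\item on $I_k$, the sequence $u^{k+1}$ is obtained from $u^k$ by the standard step with index $k$, and outside $I_k$ neither sequence has a term $d$;
\item corresponding ends of $I_k$ and $I_{k+1}$ differ by at most $1$;
\item in both directions of the array, adjacent entries differ by at most $1$, and no three consecutive entries equal $n$.
\end{enumerate}
If we fill the lines of a path one after another by Lemma \ref{lem:step}, using standard steps with consecutive indices, then the columns at the vertices form a sweep. Only the last part of (S3) needs comment. If two consecutive vertices have the value $n$ at position $i$, then the third point of their line has distance $n-1$ from $x_i$ in $\Gamma'$. Since $\Gamma'$ is sparse, this cannot happen for two consecutive lines.

\begin{lem} \label{lem:sweep}
Every sweep has the following properties.
\begin{enumerate}[$(1)$]
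\item The sequences $u^{k+1}$ and $u^k * u^{k+1}$ are $10$-good.
\item Suppose that the two ends of each $I_k$ are at least $50$ apart. Then the sequences $k \mapsto u^k_j$, for $j$ not the first or last position, and the sequences $k \mapsto u^k_{j-1}*u^k_j$ are $20$-good.
\end{enumerate}
\end{lem}
\begin{proof}
We use the following observation. If a sequence with terms in $\{n,d\}$ contains neither $dd$ nor $nnn$, then any four consecutive terms contain both $nd$ and $dn$.

(1) Suppose that one of the two sequences equals $d$ at ten consecutive positions. These lie in $I_k$, and there $u^k$ has terms in $\{n,d\}$ and does not contain $dd$. Assume $k \equiv 0,\dots,5 \pmod{12}$; the other case is the mirror image. The first eight positions contain two consecutive triples of the form $\{3r,3r+1,3r+2\}$. By the observation, each triple contains a position $a$ with $(u^k_a,u^k_{a+1},u^k_{a+2}) = (n,d,n)$. The standard step makes opposite choices on these two free runs. One choice gives $u^{k+1}$ a term $n$, and the other gives $u^k*u^{k+1}$ a term $n$. This is a contradiction.

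(2) Suppose that one of the sequences equals $d$ for $k_0 \leq k \leq k_0+19$. After taking the mirror image if necessary, which interchanges the two halves of the rule, the upper end of $I_{k_0+9}$ is at least $j+25$. Then the upper end of $I_k$ is at least $j+16$ for $k_0 \leq k \leq k_0+18$.

In our range, the sequence $k \mapsto u^k_{j-1}$ has terms in $\{n,d\}$. It does not contain $dd$. For otherwise $j-1,j \in I_k$ for some $k$, and $u^k_j = u^{k+1}_j$ by assumption, which is impossible for a successor when $u^k_{j-1} = u^{k+1}_{j-1} = d$.

Among $k_0+1,\dots,k_0+18$ there are six consecutive indices congruent to $0,\dots,5$ modulo $12$. By the observation, one of the first three and one of the last three satisfy $u^k_{j-1} = n$ and $u^{k+1}_{j-1} = d$. At both, $j-1 \in I_k$ and a run of $u^k$ starts at $j$. By (1) this run has fewer than ten terms, so it is free. Hence one of the two steps gives $u^{k+1}_j = n$, and the other gives $u^{k+1}_{j-1}*u^{k+1}_j = d*d = n$. Again this is a contradiction.
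\end{proof}

A \emph{filling} of a path $w_0,\dots,w_m$ is a choice of columns at all points of its lines that fills these lines. Its \emph{traces} are the sequences $j \mapsto c_{w_j}(i)$ for $0<i<n$, and $j \mapsto c_{w_j}(i-1)*c_{w_j}(i)$ for $0<i \leq n$. They list the virtual distances from a new point to the vertices. The filling is \emph{$r$-good} if all its columns and traces are.

A sweep starts from one given column. The next two lemmas allow us to prescribe the columns at both ends.

\begin{lem} \label{lem:rect}
Let $w_0,\dots,w_m$ be a path with $m \geq 100$ whose lines satisfy $\min \beta_L - \max \alpha_L \geq 56$. Suppose that neither $D(x,\cdot)$ nor $D(y,\cdot)$ is constantly $d$ on its vertices. Then any $10$-good columns at $w_0$ and $w_m$ extend to a $100$-good filling.
\end{lem}
\begin{proof}
We have to complete an array $e(i,j) = c_{w_j}(i)$ whose rows $0,n$ and columns $0,m$ are given. Put $a := \max \alpha_L + 3$ and $b := a+50$.

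\emph{The top and the bottom.} We make each of the rows $1,\dots,a$ a successor of the row before it. We have $D(y,w_j)+n-i>d$ for $i \leq b$. So in this part of the two given columns, every term less than $d$ is followed by the next integer. Hence a successor with the right end values exists whenever the previous row is not constantly $d$.

By induction, $e(i,j) = D(x,w_j)+i$ if this number is at most $d$, and $e(i,j) \in \{n,d\}$ otherwise. Likewise, $e(i,j-1) = e(i,j) = n$ occurs only when $D(x,w_{j-1}) = D(x,w_j) = n-i$. In that case $i < \alpha_{L_j}$, and the third point of $L_j$ has distance $n-1$ from $x_i$. So (S3) holds as before. We use standard steps for the rows $1,\dots,a-2$. The first step is possible by hypothesis, and the later ones by Lemma \ref{lem:sweep}(1).

For $i = a-1$ and $i=a$ we deviate from the standard step on the runs of row $i-1$ that meet $[50,54]$. On these runs we put $n$ at the positions $j$ with $i+j$ even. The proof of Lemma \ref{lem:sweep}(1) still applies to any ten consecutive positions that avoid these runs. So these runs lie in $[42,62]$ for the first step and in $[33,71]$ for the second, and in particular they are free. It also follows that the two new rows, and their products with the preceding rows, are $60$-good. For $50 \leq j \leq 54$ we now have $e(a,j) = n$ if and only if $a+j$ is even.

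In the same way we construct the rows $n-1,\dots,b$, so that for $50 \leq j \leq 54$ we have $e(b,j) = n$ if and only if $b+j$ is even.

\emph{The middle.} On the interval $[a,b]$ we make one sweep from column $0$ to column $50$, and another from column $m$ to column $54$. The end values are prescribed by the rows $a$ and $b$. These steps are possible since all columns involved are $10$-good on $[a,b]$, and the rows $a$ and $b$ have terms in $\{n,d\}$ with no two adjacent terms $n$.

Finally let $a<i<b$ and $51 \leq j \leq 53$. We put $e(i,j) = n$ if $i+j$ is even and $(i,j)$ is not adjacent to an entry $n$ of column $50$ or $54$. Otherwise we put $e(i,j) = d$. This creates no adjacent entries $n$. It also creates no $2 \times 2$ block of entries $d$. Indeed, a block meeting column $52$ has an entry $n$ in that column. A block in the columns $50,51$ or $53,54$ has a position with $i+j$ even in column $51$ or $53$, and either this entry or its horizontal neighbour in the block is $n$.

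Every column of the array is now a column at its vertex, and column $j$ is a successor of column $j-1$ on $I_{L_j}$. By Lemma \ref{lem:step} we have a filling. By Lemma \ref{lem:sweep}(2), a run of a column at an inner point has at most $19+53+19$ terms, and a run of a trace within the rows $a,\dots,b$ other than these two rows has at most $19+3+19$ terms. All other traces are $60$-good.
\end{proof}

We call a path a \emph{bridge} if it is of one of the following two types.
\begin{enumerate}[(a)]
\item Its length is at least $102$, its lines satisfy $\min \beta_L - \max \alpha_L \geq 1000$, and each of $D(x,\cdot)$ and $D(y,\cdot)$ is less than $d$ at some vertex other than the two ends.
\item Its length is at least $500$, both $D(x,\cdot)$ and $D(y,\cdot)$ are less than $n$ on its vertices, and along the path one of them strictly increases while the other strictly decreases.
\end{enumerate}

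\begin{lem} \label{lem:bridge}
Any $300$-good columns at the two ends of a bridge extend to a $300$-good filling.
\end{lem}
\begin{proof}
For type (a), make one standard step from each end and apply Lemma \ref{lem:rect}.

For type (b), all vertices have the same width $g$ and all lines have width $g-1$. The two vertices on a line $L$ are $\pi_L(x)$ and $\pi_L(y)$, so Lemma \ref{lem:step} allows steps in both directions. If $g \geq 200$, we sweep from both ends until $100$ lines remain. These satisfy $\min \beta_L - \max \alpha_L = g-100$, and the result follows from Lemmas \ref{lem:sweep} and \ref{lem:rect}.

Now let $g<200$. Then every filling is $300$-good. For a column this holds because its terms $d$ lie in an interval $I_L$. For a trace it holds because $c_{w_j}(i) \geq n$ requires $n-D(x,w_j) \leq i \leq D(y,w_j)$, which is true for at most $g+1$ values of $j$. So it suffices to find any filling.

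Orient the bridge so that $D(x,\cdot)$ increases. The first and last terms $n$ of a column at a vertex are $g$ positions apart, and both positions decrease by $1$ at each step. We encode such a column by the list of differences between the positions of its consecutive terms $n$. This is a list of integers, each at least $2$, with sum $g$. Its entries correspond to the runs, and in a step all runs but the last are free.

The \emph{default} choice on a run puts $n$ at its last position; on the last run this choice is the prescribed one. If it is made everywhere, then each even entry of the list is replaced by $2,\dots,2$ and each odd entry by $3,2,\dots,2$. So one step leads to a list with all entries in $\{2,3\}$, and default steps leave such a list unchanged. By symmetry, one step back from the other end also leads to such a list.

By making the opposite choice on a single free run, and the default choice on the others, we can change consecutive entries in the following ways, where each arrow is one step:
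\[
\begin{array}{ll}
(2,3) \to (5) \to (3,2), & (3,2) \to (2,3), \\
(3,3) \to (2,4) \to (2,2,2), \qquad & (2,2,2) \to (4,2) \to (3,3).
\end{array}
\]
The steps $(5) \to (3,2)$ and $(2,4) \to (2,2,2)$ are default steps. In the other steps the opposite choice is made on the first run shown.

Apply the two changes on the left repeatedly to the last entry $3$. After fewer than $100$ changes the list is $(2,\dots,2)$ or $(3,2,\dots,2)$, according to the parity of $g$. The changes on the right are their inverses. So any list with entries in $\{2,3\}$ can be turned into any other in at most $400$ steps, and default steps take care of the remaining lines.
\end{proof}

\begin{lem} \label{lem:find}
Let $\gamma$ be a path whose vertices all have distance at least $3000$ from $x$ and $y$. Suppose that each of $D(x,\cdot)$ and $D(y,\cdot)$ is less than $d$ at some vertex that is at least $1000$ steps from both ends of $\gamma$. Then $\gamma$ contains a bridge.
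\end{lem}
\begin{proof}
Choose such vertices $u$ for $x$ and $v$ for $y$, as close together on $\gamma$ as possible. If $u \neq v$, then $D(x,\cdot)$ and $D(y,\cdot)$ are at least $n$ on the vertices from $u$ to $v$. Extending this subpath by $51$ lines on each side gives a bridge of type (a).

So let $u=v$, and let $\gamma'$ be the subpath within $949$ steps of $u$. If a vertex $w$ of $\gamma'$ has $D(x,w), D(y,w) < d$ and $\omega(w) \geq 1200$, then the $102$ lines around $w$ form a bridge of type (a). Suppose there is no such vertex. Then $\omega(u)<1200$, so $D(x,u), D(y,u) < n-1800$. Hence both functions are less than $n$ on the vertices of $\gamma'$, and all these vertices have width less than $1200$.

By Lemma \ref{lem:unimodal}(2), after removing at most two lines, $\gamma'$ consists of three possibly empty parts. Both functions decrease on the first, they move in opposite directions on the second, and both increase on the third. The first and third parts have length at most $600$. So the second has length at least $1898-1202$, and it is a bridge of type (b).
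\end{proof}

\section{Proof of Theorem \ref{thm:main1}} \label{sec:proof1}

Let $\Gamma_0$ be a path of length $d+1$ with three points on each line. Let $u,u'$ be the two points of its first line that are on no other line, and let $v,v'$ be those of its last line. The four pairs between $\{u,u'\}$ and $\{v,v'\}$ are the only pairs at distance greater than $d$. Putting $D(u,v) = D(u',v') = n$ and $D(u,v') = D(u',v) = d$ defines a virtual distance with an open pair.

Suppose that $\Gamma_0 \subset \Gamma_1 \subset \dots \subset \Gamma_r = \Gamma$ have been obtained by adding arcs $Q_1,\dots,Q_r$, and that $\Gamma$ has a virtual distance $D$ with the following property:
\begin{itemize}
\item[(G)] for every point $p$ and every arc, the values of $D(p,\cdot)$ on the vertices of the arc form a $10^4$-good sequence.
\end{itemize}
Let $\{x,y\}$ be an open pair. By Lemmas \ref{lem:limit} and \ref{lem:extend}, it suffices to fill all lines of $\Gamma$ with $300$-good columns in such a way that the traces on each $Q_k$ are $10^4$-good. Property (G) then holds again after the pair is closed.

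\medskip \noindent \emph{Step 1: cutting $\Gamma$ into rooted trees.} We choose a bridge $B_k$ in $Q_k$ for $k = r, r-1, \dots, 1$. Suppose that $B_{k+1},\dots,B_r$ have been chosen. Let $F_k$ consist of all points of $\Gamma$, together with the lines of $Q_j$ not in $B_j$, for all $j>k$. Each component of $F_k$ is a tree, and it has exactly one point that lies in $\Gamma_k$ or is an inner point of some $B_j$ with $j>k$. In particular, at most two points of $Q_k$ lie in the component of $x$ or of $y$.

Discard the lines of $Q_k$ through these points. Discard also the vertices at distance less than $3000$ from $x$ or $y$; as $Q_k$ is a geodesic, they lie in two subpaths of length less than $6000$. There remains a subpath of length at least $(n-12010)/5 > 17000$. By (G) and Lemma \ref{lem:find}, it contains a bridge, which we take as $B_k$.

Deleting the lines of $B_1,\dots,B_r$ from $\Gamma$ leaves a forest. By the choice of the bridges, both $x$ and $y$ lie in the component containing $\Gamma_0$, and so does every geodesic of length less than $3000$ starting at $x$ or $y$. The path from $x$ to $y$ in this tree has length at least $d+1$. After its first and last $3000$ lines are removed, all its vertices have distance at least $3000$ from $x$ and $y$. It satisfies the other hypothesis of Lemma \ref{lem:find} at the vertices $4000$ steps from $x$ and from $y$. So it contains a bridge $B_0$, and we delete the lines of $B_0$ as well.

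Each component now contains exactly one point that is $x$, $y$, or an inner point of one of $B_0,\dots,B_r$. We call this point its \emph{root}. The ends of $B_k$ lie in components whose roots are $x$, $y$, or inner points of bridges $B_j$ with $j<k$. We therefore fill the components of $x$ and $y$, then $B_0$, then the components rooted in $B_0$, then $B_1$, and so on. The bridges are filled by Lemma \ref{lem:bridge}.

\medskip \noindent \emph{Step 2: filling a component.} We are given a $300$-good column at the root, and we work away from the root. Let $L$ be a line of the component, and let $w$ be its point nearest to the root in the tree. We call $L$ \emph{critical} if $w \notin \{\pi_L(x),\pi_L(y)\}$ and $\omega(L)<1000$.

A line that is not critical is filled by Lemma \ref{lem:step}. We use the standard step whose index is the distance in the tree from the root to $w$. If $L$ belongs to an arc of which $w$ is a vertex, then we take the other vertex on $L$ as $w'$.

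Let $L$ be critical, so that $\omega(w) = \omega(L)+2 \leq 1001$. We have $D(x,w) \geq 3000$. For otherwise $x$ is the root, the geodesic from $x$ to $w$ lies in the tree, and Lemma \ref{lem:unimodal}(1) gives $\pi_L(x) = w$. Similarly $D(y,w) \geq 3000$. Hence $D(x,w), D(y,w) < n$, and Lemma \ref{lem:unimodal}(1) shows that
\begin{equation} \label{eq:crit}
\pi_{L'}(x) = \pi_{L'}(y) = w \quad \text{for every line $L' \neq L$ through $w$.}
\end{equation}
Consequently the critical lines form disjoint paths directed away from the root. We write such a path as $w_0,\dots,w_m$ with $w_j = \pi_{L_j}(x)$. Its intervals $I_{L_j}$ are nested, and the width of its lines drops by $2$ at each step.

We claim that $\omega(w_0) \geq 1000$. The point $w_0$ is on a line $L'$ that has already been filled, and $\omega(L') = \omega(w_0)$ by \eqref{eq:crit}. If $L'$ is in the component, then it is not critical, and its point nearest to the root is not $w_0$; so $\omega(L') \geq 1000$. If $L'$ is in a bridge, then this bridge has type (a) by \eqref{eq:crit}, and again $\omega(L') \geq 1000$.

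Thus the first $101$ lines of a critical path have width at least $798$. If $m \leq 101$, we fill the path by standard steps from $w_0$. Otherwise we choose a $10$-good column at $w_m$ and make standard steps back to $w_{101}$, which is possible since $w_j = \pi_{L_j}(x)$. We then make one standard step from $w_0$ to $w_1$, and apply Lemma \ref{lem:rect} to $w_1,\dots,w_{101}$.

All lines of $\Gamma$ are filled in this way, and all columns are $300$-good.

\medskip \noindent \emph{Step 3: the traces.} Suppose that a trace on an arc $Q_k$ equals $d$ on a set $W$ of $10^4$ consecutive vertices. Then there is an $i$ with $c_w(i) \geq n$ for all $w \in W$, so that $D(x,w) \geq n-i$ and $D(y,w) \geq i$ on $W$. By symmetry we may assume that $i \geq n/2$.

If $w \in W$ has width at most $1001$, then $D(x,w) \leq n-i+1001$. In that case $D(x,\cdot)<n$ on all of $W$. So by Lemma \ref{lem:unimodal}(2), the vertices in $W$ of width at most $1001$ lie in a set $W_0$ of at most $2004$ consecutive vertices.

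The arc $Q_k$ consists of $B_k$, at most two subpaths made of lines of $B_0$, and at most four subpaths lying in components. The vertices of a path in a rooted tree are covered by two subpaths directed away from the root. Hence $W \setminus W_0$ is covered by at most $12$ subpaths with vertices in $W \setminus W_0$, each of which is made of lines of one bridge or is directed away from a root.

A subpath of the first kind has at most $301$ vertices by Lemma \ref{lem:bridge}, since all its vertices except possibly the two ends are vertices of the bridge. The lines of a subpath of the second kind have width at least $1000$. They are therefore filled by a sweep, and the subpath has fewer than $20$ vertices by Lemma \ref{lem:sweep}(2). So $|W| \leq 2004 + 12 \cdot 301 < 10^4$, a contradiction. \qed

\section{Proof of Theorem \ref{thm:main2}} \label{sec:proof2}

Now $d=3$ and $s=q$. We regard the lines and points of $\m H$ as the vertices and edges of the incidence graph of a projective plane of order $q$. We use K\"onig's theorem that the edges of a regular bipartite graph can be partitioned into perfect matchings. We also use the following form of the expander mixing lemma \cite[Thm.~5.1]{Ha}: with $v := q^2+q+1$, the number of incidences between $k$ points and $k$ lines of the plane is at most
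\begin{equation} \label{eq:mix}
(q+1)k^2/v + \sqrt{q}\, k\, (1-k/v).
\end{equation}

Let $\Gamma_0$ be obtained from $\m H$ by adding a line $\{p,a_1,\dots,a_q\}$, where $p$ is a point of $\m H$ and the $a_j$ are new. The points of $\m H$ at distance $3$ from $p$ are the edges of a $q$-regular bipartite graph. Partition them into perfect matchings $O_1,\dots,O_q$. For such a point $w$, put $D(a_j,w) = 2$ if $w \in O_j$, and $D(a_j,w) = 3$ otherwise. This defines a virtual distance with open pairs.

Let $\Gamma$ be obtained from $\Gamma_0$ by adding arcs, let $D$ be any virtual distance on it, and let $\{x,y\}$ be open. By Lemma \ref{lem:limit}, it suffices to extend $D$ to a new arc. Let its lines be $\{x,z\} \cup A$ and $\{y,z\} \cup B$, where $|A| = |B| = q-1$.

Call a line $L$ of $\Gamma$ \emph{remote} if $D(x,L) = D(y,L) = 2$, and call a point $w$ \emph{remote} if $D(x,w) = D(y,w) = 3$. All lines through a remote point are remote, and all but at most two points of a remote line are remote. We first find a set $M_0$ of remote points that meets every remote line exactly once.

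The remote lines and points of $\m H$ form a bipartite graph of minimum degree at least $q-1$. Its two sides have the same size. Indeed, the number of lines of $\m H$ on each side within distance $1$ of $x$ is $q+1$ if $x$ is in $\m H$. It is $1$ if $x$ has distance $1$ from $\m H$, because its neighbour in $\m H$ is then unique, and it is $0$ otherwise. The same holds for $y$, and no line is within distance $1$ of both $x$ and $y$.

Suppose this graph has no perfect matching. By Hall's theorem, applied to one side or the other, there is a set of $k \leq (v+1)/2$ vertices on one side with fewer than $k$ neighbours. Since $k/v < 0.51$, the bound \eqref{eq:mix} gives
\[ q-1 \leq 0.51(q+1) + 0.49\sqrt{q}, \]
which is false for $q \geq 7$. So there is a perfect matching, and we put its edges into $M_0$.

We treat the other lines in the order in which they were added. Each has at least $q-1$ points that lie neither on an earlier line nor on the other line of the same arc. If the line is remote and does not yet meet $M_0$, we add one of these points that is remote. The middle vertex of an arc is never chosen, so no line receives two points. This completes $M_0$.

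Let $M$ consist of $M_0$ and all neighbours of $x$ and $y$ in $\Gamma$. Every line of $\Gamma$ not through $x$ or $y$ meets $M$ exactly once. Put
\[ X := \{ w : D(x,w) = 3,\ w \notin M \}. \]
A line $L$ with $D(x,L) = 2$ and $y \notin L$ has exactly $q-1$ points in $X$, and the other lines have none. We colour $X$ with the elements of $A$ so that collinear points get different colours. On $\m H$ this is possible by K\"onig's theorem, and the colouring clearly extends to $\Gamma_0$. We then treat the arcs in order. If the middle vertex is in $X$, we give it a colour not used at the two ends, and we complete each of the two lines with its remaining colours.

For a point $w$ of $\Gamma$ and $a \in A$ we now define
\[
D(z,w) := \begin{cases} 1 & w \in \{x,y\}, \\ 2 & w \in M, \\ 3 & \text{otherwise,} \end{cases}
\quad
D(a,w) := \begin{cases} 1 & w = x, \\ 2 & \dist(x,w) = 1 \text{ or } w = y, \\ 2 & w \text{ has colour } a, \\ 3 & \text{otherwise.} \end{cases}
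\]
We treat $B$ in the same way with $x$ and $y$ interchanged, and we put $D = \dist$ on the new arc.

By construction, (D2) holds for a new point and an old line. Consider an old point $w$ and the line $\{x,z\} \cup A$. The nearest point is $z$ if $w=y$, and it is $x$ if $w \neq y$ and $D(x,w) \leq 2$. If $D(x,w) = 3$, it is $z$ when $w \in M$, and it is the colour of $w$ otherwise. So (D2) holds in all cases. For a pair containing a new point, $D$ has the value $1$ exactly at distance $1$, and it has the value $2$ at distance $2$. Then (D2) forces the value $3$ at distance $3$. Together with Lemma \ref{lem:close} this gives (D1). \qed

\section{Further questions}

\begin{enumerate}[$(1)$]
\item What is the least $d$ for which there is an infinite generalized $2d$-gon with three points on each line? In particular, is there such an octagon? Our argument needs long arcs, and better constants alone will not decide this.

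\item The conjecture of \cite{BD2} that no semi-finite hexagon has $\mathrm{H}(q)$ or its dual as a full subgeometry is not settled here. Theorem \ref{thm:main2} shows that it fails if the subhexagon is allowed to have order $(q,1)$. The proof uses $\m H$ only to find $M_0$ and the two colourings, which suggests that the conjecture is really a question about $1$-ovoids and related hyperplanes (see \cite{BI}). Can the points of a finite thick generalized hexagon ever be partitioned into $1$-ovoids?

\item Does Theorem \ref{thm:main2} hold for $q \in \{3,4,5\}$? For $q = 4$ and $q=5$ only the existence of the perfect matching is missing.

\item Can an infinite generalized polygon with three points on each line have a flag-transitive automorphism group?
\end{enumerate}

\end{document}
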